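\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\IB}{{\mathbb B}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IM}{{\mathbb M}}
\newcommand{\IN}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Cs}{$\mathrm{C}^*$}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Amenable operator algebras]{Amenable operator algebras are approximately
isomorphic to nuclear $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choi, Farah and Ozawa showed that an amenable operator algebra need not be
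isomorphic to a \Cs-algebra. We prove that the expected structure theorem does
hold in an approximate form. Every amenable operator algebra can be made
self-adjoint on any finite set, up to an arbitrarily small error in norm, by
uniformly bounded similarities. A separable operator algebra is amenable if and
only if it is approximately isomorphic to a nuclear \Cs-algebra. This
\Cs-algebra is unique up to $*$-isomorphism and has the same ideal lattice,
$K$-theory and bounded traces. It follows that amenability and operator
amenability coincide for operator algebras.
\end{abstract}

\maketitle

\section{Introduction}
By the theorems of Connes (\cite{connes}) and Haagerup (\cite{haagerup}), the
\Cs-algebras which are amenable in the sense of Johnson (\cite{johnson}) are
exactly the nuclear ones. For a long time it was hoped that this describes, up
to isomorphism, all amenable \emph{operator algebras}, that is, all amenable
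norm-closed subalgebras of $\IB(H)$. This is so for uniform algebras
(\cite{sheinberg}); for algebras of compact operators (\cite{willis,gifford});
for commutative subalgebras of finite von Neumann algebras (\cite{choi}); and
in fact for all commutative operator algebras (\cite{mp}). In general it is
false. Choi, Farah and Ozawa (\cite{cfo}) found a nonseparable counterexample,
which was refined by Vignati (\cite{vignati}). Structural results have since
been obtained for residually finite-dimensional algebras and for algebras with
a large ideal of compact operators (\cite{cm1,cm2}).

In this paper, we describe amenable operator algebras without such
assumptions. The algebra of \cite{cfo} is an inductive limit of subalgebras
which are uniformly similar to \Cs-algebras, so that its pathology is
invisible on finite sets. Our first theorem says that the latter is always the
case. We only need Ruan's \emph{operator amenability} (\cite{ruan}), the
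formally weaker property of having a bounded approximate diagonal in the
operator space projective tensor product.

\begin{thm}\label{thm:local}
Let $\cA$ be an operator amenable closed subalgebra of a unital \Cs-algebra
$\cC$. Then there is a constant $C$ with the following property. For every
finite set $F\subset\cA$ and every $\e>0$, there is an invertible $v\in\cC$
such that $\|v\|\|v^{-1}\|\le C$ and
\[
\dist\bigl((vxv^{-1})^*,\,v\cA v^{-1}\bigr)<\e\qquad(x\in F).
\]
\end{thm}

By \cite{cfo}, one cannot take $v$ independent of $F$ and $\e$. Nevertheless,
if $\cA$ is separable, these approximate involutions can be assembled into a
single \Cs-algebra. Its relation to $\cA$ is the hypothesis of Elliott's
intertwining argument, with bounded invertible elements in place of unitaries.
We write $\cA^\sharp$ for $\cA$ with a new unit adjoined, and
$\Ad_g(x)=gxg^{-1}$.

\begin{defn}\label{defn:ai}
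An \emph{approximate morphism} between separable Banach algebras is a bounded
sequence of linear maps $\phi_n\colon\cA\to\cB$ such that
$\|\phi_n(xy)-\phi_n(x)\phi_n(y)\|\to0$ for all $x,y\in\cA$. We say $\cA$ and
$\cB$ are \emph{approximately isomorphic} if there are approximate morphisms
$\phi_n\colon\cA\to\cB$ and $\psi_n\colon\cB\to\cA$, and invertible elements
$u_{m,n}\in\cA^\sharp$ and $u'_{m,n}\in\cB^\sharp$, uniformly bounded together
with their inverses, such that for all $x\in\cA$ and $y\in\cB$,
\begin{align*}
\lim_n\limsup_m\|\psi_m\phi_n(x)-\Ad_{u_{m,n}}(x)\|&=0,\\
\lim_n\limsup_m\|\phi_m\psi_n(y)-\Ad_{u'_{m,n}}(y)\|&=0.
\end{align*}
\end{defn}

\begin{thm}\label{thm:main}
For a separable operator algebra $\cA$, the following are equivalent.
\begin{enumerate}
\item $\cA$ is amenable.
\item $\cA$ is operator amenable.
\item $\cA$ is approximately isomorphic to a separable nuclear
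\Cs-algebra~$\cD$.
\end{enumerate}
Moreover, $\cD$ is unique up to $*$-isomorphism, and $\cA$ and $\cD$ have
isomorphic lattices of closed ideals, Murray--von Neumann semigroups,
$K$-groups, and spaces of bounded traces.
\end{thm}

Thus the approximate isomorphism classes of separable amenable operator
algebras are in bijection with the $*$-isomorphism classes of separable
nuclear \Cs-algebras. The theorem does not assert that $\cA$ is isomorphic to
$\cD$, but it shows that $\cD$ is the only \Cs-algebra to which $\cA$ can be
isomorphic. The equivalence of (1) and (2) is due to Ruan (\cite{ruan}) for
\Cs-algebras, and it holds without separability
(Corollary~\ref{cor:opamen}).

The closest precursor of Theorem~\ref{thm:local} is the result of \cite{cfo}
that a bounded representation of a countable amenable group in a countably
degree-$1$ saturated \Cs-algebra is unitarizable. There the group prescribes
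the involution, and the similarity solves a linear equation. Here the
involution is also unknown, the problem is not convex, and one cannot pass
from weak to norm approximation by the Hahn--Banach theorem. We use convexity
only to solve an auxiliary linear problem. Its solutions give a way of
renorming the Hilbert space, and the main point is that this renorming is a
strict contraction modulo operators which almost commute with a given finite
set. We then iterate it.

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}
Let $\cA\subset\cC$ be operator amenable, and assume for now that $\cA$
contains the unit of $\cC$. Let $\cC\subset\IB(H)$ be the universal
representation, so that every functional of norm one on $\cC$ is given by a
pair of unit vectors. A \emph{matrix} is always finite, and possibly
rectangular. We suppress ampliations from the notation. For example,
$[X,k]=X(1\otimes k)-(1\otimes k)X$ for a matrix $X$ over $\IB(H)$ and
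$k\in\IB(H)$. In this section amenability is used only through the following
proposition, which is proved in Appendix~\ref{sec:app}.

\begin{prop}\label{prop:fac}
There is $K\geq1$, depending only on the operator amenability constant
of $\cA$, such that the following hold.
\begin{enumerate}
\item[(a)] Every closed $\cA$-invariant subspace of $H$ is the range of an
idempotent $f\in\cA'$ with $\|f\|\le K$.
\item[(b)] For every matrix $X$ over $\cA$ and $r>0$, there is a matrix $Z$
over $\cA$ with $\|Z\|\le K/r$ and $\|X-XZX\|\le r$.
\item[(c)] For every finite-dimensional $E\subset\cA$ and $\delta>0$, there
are a linear map $s\colon\cA\to\IM_N$, a column $b\in\IM_{N,1}(\cA)$ and a row
$t\in\IM_{1,N}(\cA)$ such that $tb=1$ and
$\|s\|_{\mathrm{cb}},\|b\|,\|t\|\le K$, and the maps
\[
x\mapsto bx-s(x)b\qquad\text{and}\qquad x\mapsto xt-ts(x)
\]
have completely bounded norm at most $\delta$ on $E$.
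\end{enumerate}
\end{prop}

Put $L=2K$, $\beta=2K^2$, $\lambda=(2K^3)^{-2}$, $\theta=(1-\lambda)^{1/2}$,
$M=6L\beta^4$, and $\delta_i=(2M)^{-i}$. The constants implicit in $O(\cdot)$
depend only on~$K$.

By a \emph{metric} we mean a positive invertible $h\in\cC$. We denote by $H_h$
the space $H$ with the inner product $\langle h\xi,\eta\rangle$. The
corresponding operator norm and adjoint are
\[
\|X\|_h=\|h^{1/2}Xh^{-1/2}\|\qquad\text{and}\qquad k^{*h}=h^{-1}k^*h.
\]
We write $h\sim_c h'$ if $c^{-1}h\le h'\le ch$, in which case
$\|X\|_{h'}\le c\|X\|_h$. We omit $c$ if $c=O(1)$. Note that
$\|X\|_{g^*g}=\|gXg^{-1}\|$ for invertible $g$. We shall use the following
variant of Arveson's distance formula: for every metric $h$ and $z\in\cC$,
\begin{equation}\label{eq:dist}
\dist_h(z,\cA)\le K\sup\{\|[z,f]\|_h : f\in\cA',\ \|f\|\le1\}.
\end{equation}
Here $f$ is measured in the original norm. Indeed, by the Hahn--Banach
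theorem a nonzero distance equals $\langle z\xi,\eta\rangle_h$ for some unit
vectors $\xi,\eta\in H_h$ with $\eta\perp\cA\xi$ in $H_h$. If $f$ is the
idempotent onto $\overline{\cA\xi}$ given by (a), then
$\langle z\xi,\eta\rangle_h=\langle[z,f]\xi,\eta\rangle_h$.

A \emph{tower} consists of finite-dimensional subspaces
$1\in E_1\subset E_2\subset\cdots$ of $\cA$ and triples $(s_i,b_i,t_i)$ as in
(c) for $(E_i,\delta_i)$, such that $E_{i+1}$ contains the entries of $b_ix$,
$xt_i$ and $b_ixt_i$ for all $x\in E_i$. Towers are built by recursion, and at
each stage we may enlarge $E_{i+1}$ as we like. Fix a tower. A metric $h$ is
\emph{$i$-tame} if $\|X\|_h\le L\|X\|$ for all matrices $X$ over $E_i$. The
metric $1$ is $i$-tame for every $i$. For $k\in\IB(H)$, put
\begin{gather*}
\partial_i^h(k)=\sup\{\|[X,k]\|_h : X\text{ a matrix over }E_i,\ \|X\|\le1\},\\
\Phi_i(k)=b_i^*kb_i,\qquad \Psi_i(k)=t_ikb_i,\qquad
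\Theta_i^h(k)=\Phi_i(h)^{-1}\Phi_i(hk).
\end{gather*}
The seminorms $\partial_i^h$ increase with $i$, and
$\partial_i^h(k)\le2L\|k\|_h$ if $h$ is $i$-tame.

\begin{lem}\label{lem:step}
Let $h$ be an $(i+1)$-tame metric. Then $h'=\Phi_i(h)$ is an $i$-tame metric,
$h'\sim_{\beta^2}h$, and for every $k\in\IB(H)$,
\[
\|\Theta_i^h(k)-\lambda\Psi_i(k)\|_{h'}\le\theta\|k\|_h
\quad\text{and}\quad
\partial_i^h(\Psi_i(k))\le2L\beta\delta_i\|k\|_h.
\]
\end{lem}

\begin{proof}
We drop the index from $s$, $b$ and $t$. Since $\|b\|_h,\|t\|_h\le\beta$ and
$tb=1$, we have $h'\sim_{\beta^2}h$. The map $b\colon H_{h'}\to H_h^N$ is an
isometry with adjoint $b^+=(h')^{-1}b^*h$, and $\Theta_i^h(k)=b^+kb$. For a
matrix $X$ over $E_i$, the identity
\[
bX=\bigl(s(X)+(bX-s(X)b)t\bigr)b
\]
gives $\|X\|_{h'}\le(K+LK\delta_i)\|X\|\le L\|X\|$. Hence $h'$ is $i$-tame.

The map $t\colon H_h^N\to H_{h'}$ has norm $\|bt\|_h\le LK^2=\lambda^{-1/2}$.
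Let $t^+$ be its adjoint. Since $tb=1$, on $H_{h'}$ we have
\begin{equation}\label{eq:contr}
(b^+-\lambda t)(b-\lambda t^+)=1-2\lambda+\lambda^2tt^+\le1-\lambda.
\end{equation}
Thus $b^+-\lambda t$ has norm at most $\theta$, which proves the first
inequality. The second follows from
\[
[X,tkb]=(Xt-ts(X))kb-tk(bX-s(X)b),
\]
which holds because $k$ commutes with the scalar matrix $s(X)$.
\end{proof}

For a finite set $I=\{i_1<\dots<i_r\}\subset\IN$, put
$b_I=b_{i_r}\cdots b_{i_1}$ and
\begin{gather*}
\Phi_I(k)=\Phi_{i_1}\cdots\Phi_{i_r}(k)=b_I^*kb_I,\qquad h_I=\Phi_I(1),\\
\Theta_I^h(k)=\Phi_I(h)^{-1}\Phi_I(hk).
\end{gather*}
For $I=\emptyset$ the maps are the identity. By Lemma~\ref{lem:step}, $h_I$ is
$(\min I)$-tame. If $J<J'$, meaning that every element of $J$ is less than
every element of $J'$, then
$\Theta_{J\cup J'}^h=\Theta_J^{\Phi_{J'}(h)}\circ\Theta_{J'}^h$. Since $b_I$
has entries in $\cA$,
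\begin{equation}\label{eq:adj}
\Theta_I^1(f^*)=f^{*h_I}\qquad(f\in\cA').
\end{equation}

\begin{lem}\label{lem:pass}
Let $J<\{p\}$, let $h$ be $p$-tame, and put $h'=\Phi_J(h)$. Then
\[
\|\Theta_J^h(k)-k\|_{h'}\le M^{|J|}\partial_p^h(k)
\quad\text{and}\quad
\partial_p^{h'}(\Theta_J^h(k))\le M^{|J|}\partial_p^h(k).
\]
\end{lem}

\begin{proof}
We may assume $j=|J|\geq1$. We have $h'\sim_{\beta^{2j}}h$ and
$\Theta_J^h(k)-k=-b_J^+[b_J,k]$, where $b_J^+$ is the adjoint of the isometry
$b_J\colon H_{h'}\to H_h^N$. The Leibniz rule gives
$\|[b_J,k]\|_h\le j\beta^j\partial_p^h(k)$. As
$\|\xi\|_h\le\beta^j\|\xi\|_{h'}$ for $\xi\in H$, we obtain
$\|\Theta_J^h(k)-k\|_{h'}\le(2\beta^2)^j\partial_p^h(k)$. Since
$\|X\|_{h'}\le L\beta^{2j}\|X\|$ for matrices $X$ over $E_p$, it follows that
\[
\partial_p^{h'}(\Theta_J^h(k))
\le\bigl(\beta^{2j}+2L\beta^{2j}(2\beta^2)^j\bigr)\partial_p^h(k)
\le M^j\partial_p^h(k).\qedhere
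\]
\end{proof}

\begin{lem}\label{lem:key}
There is $0<\vartheta<1$, depending only on $K$, such that for every nonempty
finite set $I$, every $(\max I+1)$-tame metric $h$, and every $k\in\IB(H)$,
\[
\partial_{\min I}^{\Phi_I(h)}(\Theta_I^h(k))=O(\vartheta^{|I|})\|k\|_h.
\]
\end{lem}

\begin{proof}
Let $I=\{i_1<\dots<i_r\}$ and $\|k\|_h\le1$. Put $h_{r+1}=h$,
$h_j=\Phi_{i_j}(h_{j+1})$, $U_j=\Theta_{i_j}^{h_{j+1}}$ and
$R_j=U_j-\lambda\Psi_{i_j}$. For $1\le q\le r$, telescoping gives
\[
\Theta_I^h=U_1\cdots U_{q-1}R_q\cdots R_r
+\lambda\sum_{j=q}^rU_1\cdots U_{j-1}\Psi_{i_j}R_{j+1}\cdots R_r.
\]
By Lemma~\ref{lem:step} and the inequality $i_j\geq j$,
\begin{align*}
\partial_{i_q}^{h_q}(R_q\cdots R_r(k))&\le2L\theta^{r-q+1},\\
\partial_{i_j}^{h_j}(\Psi_{i_j}R_{j+1}\cdots R_r(k))&\le2L\beta^3(2M)^{-j}.
\end{align*}
Applying Lemma~\ref{lem:pass} to each term, we get
\[
\partial_{i_1}^{h_1}(\Theta_I^h(k))
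\le2LM^{q-1}\theta^{r-q+1}+2L\beta^3\sum_{j\geq q}2^{-j}.
\]
Choose $0<\gamma<1$ with $M^\gamma\theta^{1-\gamma}<1$, and take
$q=\lceil\gamma r\rceil$ and
$\vartheta=\max\{M^\gamma\theta^{1-\gamma},2^{-\gamma}\}$.
\end{proof}

Since $\|[x^{*h},f]\|_h=\|[x,f^{*h}]\|_h$, Lemma~\ref{lem:key} together with
\eqref{eq:dist} and \eqref{eq:adj} yields
\begin{equation}\label{eq:sa}
\dist_{h_I}(x^{*h_I},\cA)=O(\vartheta^{|I|})\|x\|\qquad(x\in E_{\min I}).
\end{equation}
This is not yet Theorem~\ref{thm:local}, because $\|h_I\|\|h_I^{-1}\|$ may grow
exponentially with $|I|$. The next lemma absorbs this growth into an element
of $\cA$ which almost commutes with the given finite set. We write $[l,n]$ for
$\{l,\dots,n\}$.

\begin{lem}\label{lem:root}
There is a sequence $\e_l\to0$, depending only on $K$, such that for all
$l\le n$ there is an invertible element $c=c_{l,n}$ of $\cA$ satisfying
$h_{[l,n]}\sim c^*c$ and
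\[
\|cXc^{-1}-X\|\le\e_l\|X\|\qquad\text{for all matrices $X$ over $E_l$.}
\]
\end{lem}

\begin{proof}
Put $I=[l+1,n]$ and $r=|I|$. Since $h_{[l,n]}\sim h_I$, it suffices to deal
with $h_I$. We fill in $I$ from both ends. For $0\le j\le r$, let $I_j$
consist of the $\lfloor\sqrt j\rfloor$ smallest and the
$j-\lfloor\sqrt j\rfloor$ largest elements of $I$. The metrics $h_j=h_{I_j}$
are $(l+1)$-tame, $h_0=1$, and $h_r=h_I$. The numbers
\[
\eta_j=\vartheta^{\lfloor\sqrt j\rfloor}
+M^{\lfloor\sqrt j\rfloor}\vartheta^{j-\lfloor\sqrt j\rfloor}\qquad(j\geq0)
\]
form a summable sequence.

Fix $j<r$ and write $I_j=J\cup J'$ and $I_{j+1}=J\cup\{i\}\cup J'$ with
$J<\{i\}<J'$. Since $\Phi_i(h_{J'})\sim_{\beta^2}h_{J'}$ and $\Phi_J$ is
positive, $h_{j+1}\sim_{\beta^2}h_j$. Thus $k=h_j^{-1}h_{j+1}$ is a positive
operator on $H_{h_j}$ with spectrum in $[\beta^{-2},\beta^2]$. Assume $j\geq2$,
so that $J$ and $J'$ are nonempty. As
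$k=\Theta_J^{h_{J'}}(h_{J'}^{-1}\Phi_i(h_{J'}))$, Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:k1}
\partial_{l+1}^{h_j}(k)=O(\eta_j).
\end{equation}
Let $f\in\cA'$ be a contraction and put $f_0=\Theta_{J'}^1(f^*)$. By
Lemma~\ref{lem:key}, $\partial_{\min J'}^{h_{J'}}(f_0)=O(\vartheta^{|J'|})$. By
\eqref{eq:adj},
\[
f^{*h_j}=\Theta_J^{h_{J'}}(f_0)\quad\text{and}\quad
f^{*h_{j+1}}=\Theta_{J\cup\{i\}}^{h_{J'}}(f_0),
\]
and by Lemma~\ref{lem:pass} both are within $O(\eta_j)$ of $f_0$ in the norm
$\|\cdot\|_{h_j}$. Since $f^{*h_j}k=kf^{*h_{j+1}}$, we obtain
\begin{equation}\label{eq:k2}
\|[k,f]\|_{h_j}=\|k(f^{*h_{j+1}}-f^{*h_j})\|_{h_j}=O(\eta_j).
\end{equation}

The square root $k^{1/2}$ belongs to $\cC$. For any matrix $X$, the commutator
$Y=[X,k^{1/2}]$ solves $k^{1/2}Y+Yk^{1/2}=[X,k]$, and so
$\|Y\|_{h_j}\le\beta\|[X,k]\|_{h_j}$. Hence \eqref{eq:k1} and \eqref{eq:k2}
also hold for $k^{1/2}$. By \eqref{eq:dist}, there is $a\in\cA$ with
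$\|a-k^{1/2}\|_{h_j}=O(\eta_j)$. It satisfies $\|a\|_{h_j}=O(1)$ and
$\partial_{l+1}^{h_j}(a)=O(\eta_j)$. Put
\[
c_j=\Psi_l(a)=a-t_l[b_l,a]\in\cA.
\]
Then
\[
\|c_j-k^{1/2}\|_{h_j}=O(\eta_j)\quad\text{and}\quad
\partial_l^{h_j}(c_j)=O(\min\{\eta_j,\delta_l\}),
\]
where the bound by $\delta_l$ comes from Lemma~\ref{lem:step}.

There is $j_0\geq2$, depending only on $K$, such that
$\|c_j-k^{1/2}\|_{h_j}\le(2\beta)^{-1}$ whenever $j\geq j_0$. For such $j$ we
have $\|1-\beta^{-1}c_j\|_{h_j}<1$, so $c_j$ is invertible in $\cA$, and
$\|c_j^{-1}\|_{h_j}\le2\beta$. Since $\|k^{1/2}\xi\|_{h_j}=\|\xi\|_{h_{j+1}}$,
we also have
\[
h_{j+1}\sim_{1+O(\eta_j)}c_j^*h_jc_j.
\]
For $j<j_0$ we take $c_j=1$ instead. Put $d_j=c_0c_1\cdots c_{j-1}$. The
summability of $(\eta_j)$ implies that $h_j\sim d_j^*d_j$ for all $j\le r$.
Thus $c=d_r$ satisfies $h_I\sim c^*c$, and for a matrix $X$ over $E_l$,
\[
\|cXc^{-1}-X\|\le\sum_{j<r}\bigl\|\Ad_{d_j}([X,c_j]c_j^{-1})\bigr\|
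=O\Bigl(\sum_{j=0}^\infty\min\{\eta_j,\delta_l\}\Bigr)\|X\|.
\]
The last sum tends to $0$ as $l\to\infty$, by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose first that $1\in\cA$, and take a tower with $F\subset E_1$. Let
$h=h_{[l,n]}$, $c=c_{l,n}$ and $v=h^{1/2}c^{-1}$. Then $v^*v\sim1$ and
$v\cA v^{-1}=h^{1/2}\cA h^{-1/2}$. For $x\in F$,
\[
\|vxv^{-1}-h^{1/2}xh^{-1/2}\|=\|v(x-cxc^{-1})v^{-1}\|=O(\e_l)\|x\|.
\]
The adjoint of $h^{1/2}xh^{-1/2}$ is $h^{1/2}x^{*h}h^{-1/2}$. Hence, by
\eqref{eq:sa},
\[
\dist\bigl((vxv^{-1})^*,v\cA v^{-1}\bigr)=O(\e_l+\vartheta^{n-l})\|x\|.
\]
This is less than $\e$ if $l$ and $n-l$ are large.

If $1\notin\cA$, apply this to the operator amenable algebra $\cA+\IC1$. For
$x\in F$ we get $y\in\cA$ and $\mu\in\IC$ with
$\|(vxv^{-1})^*-vyv^{-1}-\mu\|<\e/2$. The character of $v(\cA+\IC1)v^{-1}$
with kernel $v\cA v^{-1}$ extends to a state on $\cC$. Applying this state
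shows $|\mu|<\e/2$, so $\mu$ can be dropped.
\end{proof}

Write $\cA_\infty=\ell_\infty(\IN,\cA)/c_0(\IN,\cA)$. Theorem~\ref{thm:local}
shows that $\cA_\infty$ always has the local structure of the example in
\cite{cfo}.

\begin{cor}\label{cor:seq}
Let $\cA\subset\cC$ and $C$ be as in Theorem~\ref{thm:local}. Every separable
subset of $\cA_\infty$ lies in a separable closed subalgebra of $\cA_\infty$
which is conjugated onto a \Cs-algebra by some $v\in\cC_\infty$ with
$\|v\|\|v^{-1}\|\le C$.
\end{cor}

\begin{proof}
Lift a dense sequence in the subset to $x^1,x^2,\ldots\in\ell_\infty(\IN,\cA)$.
Take $v_n$ of norm one for $F=\{x_n^1,\dots,x_n^n\}$ and $\e=1/n$, and put
$v=(v_n)$. Then $v\cA_\infty v^{-1}$ contains the \Cs-algebra generated by the
elements $vx^iv^{-1}$.
\end{proof}

For instance, if $\cA$ is amenable and commutative, then
Corollary~\ref{cor:seq} makes it isomorphic to a closed subalgebra of a
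commutative \Cs-algebra, which is self-adjoint by \cite{sheinberg}. This
recovers the theorem of Marcoux and Popov (\cite{mp}).

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
The substance of Theorem~\ref{thm:main} is the following proposition. The rest
consists of general facts about approximate isomorphisms, which are proved in
Section~\ref{sec:ai}.

\begin{prop}\label{prop:exist}
Every separable operator amenable operator algebra $\cA$ is approximately
isomorphic to a separable \Cs-algebra $\cD$, by maps $\phi_n$ and $\psi_n$
which are uniformly completely bounded.
\end{prop}

\begin{proof}
Assume first that $\cA$ is unital, and keep the notation of
Section~\ref{sec:local}. We build a tower whose union $\cA_0$ is a dense
subalgebra of $\cA$, together with bases $F_1\subset F_2\subset\cdots$ of the
spaces $E_n$. From now on, $h_n$ denotes $h_{[1,n]}$.

Suppose that $E_i$ and $(s_i,b_i,t_i)$ have been chosen for $i\le n$. They
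determine $h_{[l,n]}$, and we fix $c_{l,n}$ as in Lemma~\ref{lem:root} for
$l\le n$. Put
\[
g_n=c_{1,n},\qquad B_n=b_{[1,n]}g_n^{-1},\qquad
w_{n,j}=g_ng_j^{-1}c_{j+1,n}^{-1}\quad(j<n).
\]
Then $h_n\sim g_n^*g_n$ and $B_n^*B_n\sim1$. Proposition~\ref{prop:fac}(b)
gives a row $Z$ of norm $O(1)$ with $\|1-ZB_n\|\le1/2$. Hence $B_n$ has a left
inverse $T_n$ over $\cA$ of norm $O(1)$. For $x\in F_n$, choose $y_n(x)\in\cA$
with
\[
\|x^{*h_n}-y_n(x)\|_{h_n}\le\dist_{h_n}(x^{*h_n},\cA)+\vartheta^n.
\]
In addition to what is required of a tower, we let $E_{n+1}$ contain
\begin{itemize}
\item $E_nE_n$ and the $n$-th term of a fixed dense sequence in $\cA$;
\item $t_ns_n(\cA)b_n$ and the entries of $B_n$ and $T_n$;
\item $g_n^{\pm1}$, $\Ad_{g_n}(E_n)$, and $\Ad_{g_n}(y_j(x))$ for $j\le n$ and
$x\in F_j$;
\item $w_{n,j}^{\pm1}$ and $\Ad_{w_{n,j}}(E_n)$ for $j<n$.
\end{itemize}
This completes the recursion.

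Let $n<m$ and $c=c_{n+1,m}$. The metric $h=h_{[n+1,m]}$ is $(n+1)$-tame. Thus
$\|B_n\|_h$ and $\|T_n\|_h$ are $O(1)$, and so $B_n^*hB_n\sim h$. It follows
that
\[
g_m^*g_m\sim h_m=g_n^*B_n^*hB_ng_n\sim g_n^*hg_n\sim(cg_n)^*(cg_n).
\]
This says that $\|w_{m,n}^{\pm1}\|=O(1)$. As $g_mg_n^{-1}=w_{m,n}c$,
Lemma~\ref{lem:root} gives, for matrices $X$ over $E_{n+1}$,
\begin{equation}\label{eq:coh}
\|\Ad_{g_mg_n^{-1}}(X)-\Ad_{w_{m,n}}(X)\|=O(\e_{n+1})\|X\|.
\end{equation}
Below we only consider $n$ so large that $\e_l\le1/2$ for all $l>n$. Then
$\|cXc^{-1}\|$ lies between $\frac12\|X\|$ and $\frac32\|X\|$. Hence there is
$C_1=O(1)$ such that
\begin{equation}\label{eq:bilip}
C_1^{-1}\|X\|\le\|g_n^{-1}Xg_n\|_{h_m}\le C_1\|X\|
\end{equation}
for all $m\geq n$ and all matrices $X$ over $E_{n+1}$.

Since $E_n\subset g_n^{-1}E_{n+1}g_n$, it follows that
\[
\pi(x)=(h_m^{1/2}xh_m^{-1/2})_{m=1}^\infty\in\cC_\infty
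\]
defines an injective homomorphism on $\cA_0$. Let $\cD_0=\pi(\cA_0)$ and let
$\cD$ be its closure. The maps $\alpha_n=\pi\circ\Ad_{g_n^{-1}}$ are algebra
isomorphisms from $\cA_0$ onto $\cD_0$, and by \eqref{eq:bilip}
\begin{equation}\label{eq:alpha}
C_1^{-1}\|X\|\le\|\alpha_n(X)\|\le C_1\|X\|
\qquad\text{for matrices $X$ over $E_{n+1}$.}
\end{equation}

We claim that $\cD$ is self-adjoint. Fix $x\in F_p$ and write $y_n=y_n(x)$ for
$n\geq p$. In this paragraph the implicit constants may also depend on $x$ and
$p$. Applying Lemma~\ref{lem:key} to $[p,n]$ and then Lemma~\ref{lem:pass} to
$[1,p-1]$, we get
\[
\|[x,\Theta_{[1,n]}^1(k)]\|_{h_n}=O(\vartheta^n)\|k\|\qquad(k\in\IB(H)).
\]
As in \eqref{eq:sa}, this gives $\|x^{*h_n}-y_n\|_{h_n}=O(\vartheta^n)$. It
also applies to
\[
k_n=h_n^{-1}h_{n+1}=\Theta_{[1,n]}^1(b_{n+1}^*b_{n+1}),
\]
which is positive on $H_{h_n}$ with spectrum in $[\beta^{-2},\beta^2]$. Since
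$x^{*h_{n+1}}=k_n^{-1}x^{*h_n}k_n$, we obtain
$\|x^{*h_{n+1}}-x^{*h_n}\|_{h_n}=O(\vartheta^n)$. Therefore
$\|y_{n+1}-y_n\|_{h_{n+1}}=O(\vartheta^n)$. Now
$\Ad_{g_{n+1}}(y_{n+1}-y_n)$ lies in $E_{n+2}$, so \eqref{eq:bilip} shows that
$\|y_{n+1}-y_n\|_{h_m}=O(\vartheta^n)$ uniformly in $m>n$. Summing,
\[
\|x^{*h_m}-y_n\|_{h_m}\le\|x^{*h_m}-y_m\|_{h_m}
+\sum_{j=n}^{m-1}\|y_{j+1}-y_j\|_{h_m}=O(\vartheta^n).
\]
Letting $m\to\infty$ gives $\|\pi(x)^*-\pi(y_n)\|=O(\vartheta^n)$. Hence
$\pi(x)^*\in\cD$, and $\cD$ is a separable unital \Cs-algebra.

Next we define the approximate morphisms. By \eqref{eq:alpha} and Wittstock's
extension theorem, the restriction of $s_{n+1}\circ\alpha_n^{-1}$ to
$\alpha_n(E_{n+1})$ extends to a matrix-valued map $\tilde s_n$ on $\cD$ with
$\|\tilde s_n\|_{\mathrm{cb}}\le KC_1$. Put
\[
\phi_n(x)=\alpha_n(t_ns_n(x)b_n)\quad\text{and}\quad
\psi_n(z)=t_{n+1}\tilde s_n(z)b_{n+1}
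\]
for $x\in\cA$ and $z\in\cD$. These maps have completely bounded norm $O(1)$.
We have $\|t_is_i(x)b_i-x\|\le K\delta_i\|x\|$ for $x\in E_i$. Also, if
$z\in\pi(E_n)$, then $\alpha_n^{-1}(z)$ lies in $E_{n+1}$ and has norm at most
$C_1\|z\|$. Therefore
\begin{equation}\label{eq:close}
\|\phi_n(x)-\alpha_n(x)\|\to0\quad\text{and}\quad
\|\psi_n(z)-\alpha_n^{-1}(z)\|\to0
\end{equation}
for $x\in\cA_0$ and $z\in\cD_0$. By density, $(\phi_n)$ and $(\psi_n)$ are
approximate morphisms.

It is enough to check the two conditions of Definition~\ref{defn:ai} on
$\cA_0$ and $\cD_0$. Since $\alpha_m^{-1}\alpha_n=\Ad_{g_mg_n^{-1}}$, the first
follows from \eqref{eq:coh} and \eqref{eq:close}, with $u_{m,n}=w_{m,n}$. For
the second, let $z\in\pi(E_n)$, $y=\alpha_n^{-1}(z)\in E_{n+1}$ and $m>n$. The
element $\alpha_m^{-1}(z)-\Ad_{w_{m,n}}(y)$ lies in $E_{m+1}$, and it has norm
$O(\e_{n+1})\|z\|$ by \eqref{eq:coh}. Applying $\alpha_m$, we get
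\[
\|z-\Ad_{\alpha_m(w_{m,n})}(\alpha_m\alpha_n^{-1}(z))\|=O(\e_{n+1})\|z\|.
\]
The elements $\alpha_m(w_{m,n}^{\pm1})$ have norm $O(1)$ by \eqref{eq:alpha}.
So the second condition holds with $u'_{m,n}=\alpha_m(w_{m,n}^{-1})$.

So far the conjugating elements lie in the unital algebras $\cA$ and $\cD$.
For an arbitrary $\cA$, we carry out the construction for $\cA^\sharp$ and
call the resulting \Cs-algebra $\tilde\cD$. Let $\chi$ be the character of
$\cA^\sharp$ with kernel $\cA$. The character $\chi\circ\alpha_n^{-1}$ of
$\cD_0$ does not depend on $n$, and it is bounded by \eqref{eq:alpha}. Let
$\chi'$ be its extension to $\tilde\cD$ and put $\cD=\ker\chi'$, so that
$\cD^\sharp=\tilde\cD$. The maps $x\mapsto\phi_n(x)-\chi'(\phi_n(x))1$ on
$\cA$ and $z\mapsto\psi_n(z)-\chi(\psi_n(z))1$ on $\cD$ are as required, since
the subtracted terms tend to $0$ by \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
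Clearly (1) implies (2). Assume (2) and take $\cD$ from
Proposition~\ref{prop:exist}. By Lemma~\ref{lem:transfer} below, $\cD$ is
operator amenable, and hence nuclear by \cite{ruan} and \cite{connes}. This
gives (3). Nuclear \Cs-algebras are amenable (\cite{haagerup}), so (3) implies
(1) by the same lemma. The uniqueness of $\cD$ follows from
Lemma~\ref{lem:trans} and Theorem~\ref{thm:unique}, and the last assertion is
Proposition~\ref{prop:inv}.
\end{proof}

\begin{cor}\label{cor:opamen}
Every operator amenable operator algebra is amenable.
\end{cor}

\begin{proof}
By the usual closing-off argument, $\cA^\sharp$ is a directed union of
separable unital subalgebras which are operator amenable with a common
constant. All bounds in the above proof depend only on this constant, and
nuclear \Cs-algebras are $1$-amenable. Hence the subalgebras are amenable with
a common constant. It follows that $\cA^\sharp$, and so $\cA$, is amenable
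(Proposition~2.3.17 in \cite{runde}).
\end{proof}

\section{Approximate isomorphisms}\label{sec:ai}
In this section, we show that approximate isomorphism retains the structure
listed in Theorem~\ref{thm:main}. We use the notation of
Definition~\ref{defn:ai}, and extend all maps unitally to the unitizations.
Note that if $u$ is invertible, then $\psi_m(u)$ is invertible for large $m$,
and its inverse is asymptotic to $\psi_m(u^{-1})$.

\begin{lem}\label{lem:trans}
Approximate isomorphism is an equivalence relation.
\end{lem}

\begin{proof}
Only transitivity needs a proof. Let $(\phi_n,\psi_n)$ relate $\cA$ to $\cB$.
Let $(\phi'_n,\psi'_n)$ relate $\cB$ to a third algebra, with conjugating
elements $w_{m,n}\in\cB^\sharp$. Consider $\phi'_{r(n)}\phi_n$ and
$\psi_{r(n)}\psi'_n$, where $r(n)\geq n$. If $r$ grows fast enough, these are
approximate morphisms, and
\begin{align*}
\psi_{r(m)}\psi'_m\phi'_{r(n)}\phi_n(x)
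&\approx\psi_{r(m)}\bigl(\Ad_{w_{m,r(n)}}(\phi_n(x))\bigr)\\
&\approx\Ad_{\psi_{r(m)}(w_{m,r(n)})}\bigl(\psi_{r(m)}\phi_n(x)\bigr)\\
&\approx\Ad_{\psi_{r(m)}(w_{m,r(n)})u_{r(m),n}}(x),
\end{align*}
with errors vanishing under $\lim_n\limsup_m$. Indeed, fix a dense sequence
$(x_i)$ in $\cA$. The first line asks that $r(n)$ be large relative to
$\phi_n(x_1),\dots,\phi_n(x_n)$. The second asks that $\psi_{r(m)}$ be
multiplicative up to $1/m$ on products of at most three of the elements
$w_{m,j}^{\pm1}$ and $\phi_j(x_i)$, for $i,j\le m$. The other composition is
treated in the same way.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $\cA$ and $\cB$ be approximately isomorphic operator algebras. If $\cB$ is
amenable, then so is $\cA$. The same holds for operator amenability if the
maps $\psi_m$ are uniformly completely bounded.
\end{lem}

\begin{proof}
Given a finite $F\subset\cA$ and $\e>0$, fix $n$ such that
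$\|\psi_m\phi_n(x)-\Ad_{u_{m,n}}(x)\|<\e$ for all $x\in F$ and all large $m$.
From a bounded approximate diagonal of $\cB^\sharp$, take an algebraic tensor
$d$ with product $1$ such that $\|\phi_n(x)d-d\phi_n(x)\|<\e$ for $x\in F$. Put
$\rho_m=\Ad_{u_{m,n}}^{-1}\circ\psi_m$ and $d_m=(\rho_m\otimes\rho_m)(d)$. The
norm of $d_m$ is bounded independently of $F$, $\e$ and $m$, and its product
tends to $1$. For $x\in F$, $\limsup_m\|xd_m-d_mx\|$ is at most a fixed
multiple of $\e$. Thus $\cA^\sharp$ has a bounded approximate diagonal.
\end{proof}

The next proof combines the unitarization argument of \cite{cfo} with
Elliott's intertwining (see Section~2.3 in \cite{rordam}). A similar use of
Haagerup's approximate diagonal in an intertwining occurs in \cite{cssww}.

\begin{thm}\label{thm:unique}
Approximately isomorphic separable nuclear \Cs-algebras $\cA$ and $\cB$ are
$*$-isomorphic.
\end{thm}

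\begin{proof}
The sequence $(\phi_n)$ defines a bounded unital homomorphism
$\phi\colon\cA^\sharp\to(\cB^\sharp)_\infty$. By Theorem~3.1 in
\cite{haagerup}, $\cA^\sharp$ has an approximate diagonal consisting of finite
sums $\sum a_i^*\otimes a_i$ with $\sum\|a_i\|^2\le1$. The corresponding
elements $h=\sum\phi(a_i)^*\phi(a_i)$ satisfy
\[
\|h\phi(x)-\phi(x^*)^*h\|\to0\qquad(x\in\cA).
\]
Since $\sum\phi(a_i^*)\phi(a_i)\to1$, they eventually satisfy
$\frac12\|\phi\|^{-2}\le h\le\|\phi\|^2$. A diagonal argument gives a positive
invertible $h\in(\cB^\sharp)_\infty$ with $h\phi(x)=\phi(x^*)^*h$ for all $x$.
Lift $h^{1/2}$ to an invertible element $(v_n)$ of
$\ell_\infty(\IN,\cB^\sharp)$. Then $\Ad_{v_n}\circ\phi_n$ asymptotically
preserves adjoints. Likewise, so does $\Ad_{v'_n}\circ\psi_n$ for suitable
$(v'_n)$. The new maps satisfy Definition~\ref{defn:ai}, with $u_{m,n}$
replaced by $v'_m\psi_m(v_n)u_{m,n}$ for large $m$, and similarly for
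$u'_{m,n}$.

We may therefore assume that $\phi_n$ and $\psi_n$ asymptotically preserve
adjoints. Then $\lim_n\limsup_m\|[x,u_{m,n}^*u_{m,n}]\|=0$ for all $x\in\cA$,
so we may replace $u_{m,n}$ by the unitary in its polar decomposition. The
same applies to $u'_{m,n}$.

We now choose recursively $n_1<n_2<\cdots$, maps $\rho_j$, and finite subsets
$F_j$ of their domains. The map $\rho_j$ is a unitary conjugate of
$\phi_{n_j}$ for odd $j$ and of $\psi_{n_j}$ for even $j$. The set $F_j$
contains $\rho_{j-1}(F_{j-1})$ and the first $j$ terms of a fixed dense
sequence. We require
\[
\|\rho_{j+1}\rho_j(x)-x\|<2^{-j}\qquad(x\in F_j).
\]
To arrange this, we take $n_j$ so large that the relevant $\limsup_m$ in
Definition~\ref{defn:ai} is less than $2^{-j}$ on $F_j$. Every sufficiently
large $n_{j+1}$ then works, because the image of a fixed unitary under
$\phi_m$ or $\psi_m$ is asymptotically unitary. For $x\in F_j$,
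\[
\|\rho_{j+2}(x)-\rho_j(x)\|
\le\|\rho_{j+2}\|\,\|x-\rho_{j+1}\rho_j(x)\|+2^{-j-1}.
\]
Since $\sup_j\|\rho_j\|<\infty$, the odd and the even subsequences converge
pointwise. Their limits are mutually inverse $*$-homomorphisms.
\end{proof}

\begin{prop}\label{prop:inv}
Approximately isomorphic separable amenable operator algebras $\cA$ and $\cB$
have isomorphic spaces of bounded traces, Murray--von Neumann semigroups,
$K$-groups, and lattices of closed ideals.
\end{prop}

\begin{proof}
Fix a nonprincipal ultrafilter $\omega$ on $\IN$. The bounded linear maps
$\tau\mapsto\lim_\omega\tau\circ\phi_n$ and
$\tau\mapsto\lim_\omega\tau\circ\psi_m$ send bounded traces to bounded traces.
They are mutually inverse because traces are invariant under similarity.

Let $e$ be an idempotent matrix over $\cA$ or $\cA^\sharp$. For large $n$,
$\phi_n(e)$ is close to an idempotent, whose class we denote by
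$\phi_{n*}[e]$. Any given equivalence or direct sum of idempotents is
respected for large $n$. For all large $n$ and then all large $m$, we have
$\psi_{m*}\phi_{n*}[e]=[e]$. Applying $\phi_{l*}$ with $m$ and then $l$ large,
we find that $\phi_{n*}[e]=\phi_{l*}[e]$ for all large $l$. So $\phi_{n*}[e]$
is eventually constant, and the same is true for $\psi_{m*}$. The eventual
values give mutually inverse isomorphisms of the semigroups and of the
$K_0$-groups. The argument for $K_1$ is identical, with invertible matrices in
place of idempotents.

For a closed ideal $\cI\subset\cA$, put
$p(y)=\lim_\omega\dist(\psi_m(y),\cI)$. This is a submultiplicative seminorm
on $\cB^\sharp$ with $p\le c\|\cdot\|$ for some $c$. Its kernel $\psi^*\cI$ is
a closed ideal of $\cB$. We claim that
\[
c^{-1}p(y)\le\dist(y,\psi^*\cI)\le4cKp(y)\qquad(y\in\cB),
\]
where $K$ is the constant for $\cB^\sharp$. The first inequality is clear. If
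$p(y)>0$, Proposition~\ref{prop:fac}(b) with $r=2cKp(y)$ gives $y_1=yzy$ with
$\|y-y_1\|\le2cKp(y)$ and $p(y_1)\le p(y)/2$. Iteration proves the second
inequality. Now for $x\in\cA$, Definition~\ref{defn:ai} shows that
$\lim_\omega p(\phi_n(x))=0$ if and only if $x\in\cI$. By the claim, this says
that $\phi^*\psi^*\cI=\cI$, where $\phi^*$ is defined in the same way as
$\psi^*$. By symmetry, the order-preserving maps $\phi^*$ and $\psi^*$ are
mutually inverse.
\end{proof}

\appendix
\section{A factorization through matrix algebras}\label{sec:app}
We prove Proposition~\ref{prop:fac}. Part (a), and the bicommutant argument
below, go back to Gifford (\cite{gifford}). For (b) and (c) we need an
auxiliary statement about the commutant of $\cA$, whose proof we include for
lack of a published reference.

The Haagerup tensor norm is dominated by the operator space projective norm.
Hence an approximate diagonal gives a constant $K_0\geq1$ and nets of rows
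$t_\nu$ and columns $b_\nu$ over $\cA$ such that
$\|t_\nu\|,\|b_\nu\|\le K_0^{1/2}$, $t_\nu b_\nu=1$, and
$\|[x,t_\nu kb_\nu]\|\to0$ for all $x\in\cA$ and $k\in\IB(H)$. Limits in $\nu$
are taken in the weak$^*$ topology along a fixed cofinal ultrafilter. The map
\[
P(k)=\lim_\nu t_\nu kb_\nu
\]
is an $\cA'$-bimodule projection from $\IB(H)$ onto $\cA'$ with
$\|P\|_{\mathrm{cb}}\le K_0$. If $e$ is the orthogonal projection onto an
invariant subspace $V$, then $P(e)$ maps $H$ into $V$ and fixes $V$ pointwise.
This proves (a).

\begin{lem}\label{lem:comm}
There is an invertible $S\in\IB(H)$ with $\|S\|\|S^{-1}\|\le K_1:=4K_0^2$ such
that $S\cA'S^{-1}$ is an injective von Neumann algebra.
\end{lem}

\begin{proof}
Call a unital completely contractive homomorphism $\rho$ from $\cA'$ into a
\Cs-algebra \emph{admissible} if $\gamma:=\inf\|\rho(Y)\|$ is positive, where
$Y$ ranges over the matrices over $\cA'$ of norm one. We claim that then
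$\gamma\geq K_1^{-1}$. Given such a $Y$, the functional calculus gives a
matrix $Z_0$ over $\IB(H)$ with $\|Z_0\|\le2K_0$ and
$\|Y-YZ_0Y\|\le(2K_0)^{-1}$. Then $Z=P(Z_0)$ satisfies $\|Y-YZY\|\le1/2$, and
so
\[
\gamma/2\le\|\rho(YZY)\|\le2K_0^2\|\rho(Y)\|^2.
\]
Taking the infimum over $Y$ proves the claim.

By the claim, an ultraproduct of admissible homomorphisms is admissible. By
Zorn's lemma, there is an admissible $\rho$ for which the family of matrix
norms $\|\rho(\cdot)\|$ is minimal. Paulsen's similarity theorem (Theorem~9.1
in \cite{paulsen}), applied to $\rho^{-1}$, gives $S$ with
$\|S\|\|S^{-1}\|\le K_1$ and $\|SYS^{-1}\|\le\|\rho(Y)\|$ for all $Y$. By
minimality, equality holds. For the rest of this proof we conjugate $\cA$,
$t_\nu$ and $b_\nu$ by $S$, and redefine $P$ accordingly. Now every admissible
homomorphism of $\cA'$ is completely isometric.

The operator $h=\lim_\nu b_\nu^*b_\nu$ is invertible. Put
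$W_\nu=b_\nu h^{-1/2}$ and $T_\nu=h^{1/2}t_\nu$. The map
$\Gamma(k)=\lim_\nu W_\nu^*kW_\nu$ is unital and completely positive, and it
agrees with $\Ad_{h^{1/2}}$ on $\cA'$. So it is completely isometric on
$\cA'$. Let $\cI\subset\IB(H)$ be an injective envelope of the operator system
generated by $\cA'$ (\cite{hamana}; see Chapter~15 in \cite{paulsen}). It is
an injective operator system containing $\cA'$, and a unital completely
positive map on $\cI$ which is completely isometric on $\cA'$ is isometric on
$\cI$. Thus $\Gamma$ is isometric on $\cI$.

On the other hand, let $\mu=(1+\sup_\nu\|T_\nu\|)^{-2}$. As in
\eqref{eq:contr}, $T_\nu W_\nu=1$ implies
$\lim_\nu\|(W_\nu-\mu T_\nu^*)\eta\|^2\le1-\mu$ for unit vectors $\eta$. If
$P(k)=0$, then for unit vectors $\xi$ and $\eta$,
\[
|\langle\Gamma(k)\xi,\eta\rangle|
=\lim_\nu|\langle kW_\nu\xi,(W_\nu-\mu T_\nu^*)\eta\rangle|
\le(1-\mu)^{1/2}\|k\|.
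\]
Hence $\cI\cap\ker P=0$. For $k\in\cI$, the element $k-P(k)$ lies in this
intersection. So $\cA'=\cI$ is self-adjoint and injective.
\end{proof}

The commutant $\cN=S\cA''S^{-1}$ is then also an injective von Neumann algebra.
By (a), every closed $\cA$-invariant subspace is $\cA''$-invariant. So a
vector functional which annihilates $\cA$ annihilates $\cA''$, and therefore
$\cA''=\cA^{\perp\perp}$ inside $\cC''=\cC^{**}$. By Goldstine's theorem and
convexity, every matrix over $\cA''$ is a strong$^*$ limit of matrices over
$\cA$ of no greater norm. We take $K=2K_1^2$.

For (b), the functional calculus in $\cN$ gives a matrix $Z$ over $\cA''$ with
$\|Z\|\le K/r$ and $\|X-XZX\|\le r/2$. Thus the convex set of all $X-XZX$,
with $Z$ over $\cA$ and $\|Z\|\le K/r$, has an element of norm at most $r/2$
in its weak$^*$ closure. By the Hahn--Banach theorem, it contains an element
of norm at most $r$.

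For (c), we use that injective von Neumann algebras are semidiscrete
(\cite{connes76}; see Section~9.3 in \cite{bo}). This gives nets of unital
completely positive maps $s\colon\cN\to\IM_N$ and $\sigma\colon\IM_N\to\cN$
with $\sigma s\to\mathrm{id}$ in the point-weak$^*$ topology. Factoring the
positive matrix $[\sigma(e_{ij})]$ and replacing $s$ by a finite ampliation,
we can write $\sigma=b^*(\cdot)b$ for an isometric column $b$ over $\cN$. By
the Schwarz inequality,
\[
|bx-s(x)b|^2\le x^*x-x^*\sigma s(x)-\sigma s(x)^*x+\sigma s(x^*x)\to0
\]
in the weak$^*$ topology, for all $x\in\cN$. With $t=b^*$, it follows that
$bx-s(x)b$ and $(xt-ts(x))^*$ tend to $0$ strongly. Conjugate back by $S$, and
approximate $b$ and $t$ by matrices over $\cA$. We obtain a net of triples
$(s,b,t)$ over $\cA$ with $\|s\|_{\mathrm{cb}},\|b\|,\|t\|\le K_1$ such that,
for a basis $x_1,\dots,x_d$ of $E$, the tuples
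\[
\Bigl(tb-1,\ \bigl(|bx_j-s(x_j)b|^2\bigr)_{j},\
\bigl(|(x_jt-ts(x_j))^*|^2\bigr)_{j}\Bigr)\in\cC^{2d+1}
\]
tend to $0$ in the weak operator topology. This is the weak topology of
$\cC^{2d+1}$, since the representation is universal. The set of tuples coming
from all triples bounded by $K_1$ is convex: for $0\le\mu\le1$, combine
$(s,b,t)$ and $(s',b',t')$ into
\[
s\oplus s',\qquad
\begin{bmatrix}\mu^{1/2}b\\(1-\mu)^{1/2}b'\end{bmatrix},\qquad
\begin{bmatrix}\mu^{1/2}t&(1-\mu)^{1/2}t'\end{bmatrix}.
\]
Hence this set contains tuples of arbitrarily small norm. Replacing $t$ by
$(tb)^{-1}t$ and using that $E$ is finite-dimensional, we obtain (c).

\end{document}
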